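\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{thmout}{Theorem}
\renewcommand{\thethmout}{\Alph{thmout}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CM}{\mathcal{C}_M}
\newcommand{\wt}{\widetilde}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\flux}{flux}

\begin{document}

\title{\textbf{\textsc{multiply connected wandering domains of entire functions: boundary regularity and shape}}}
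\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how smooth the boundary of a multiply connected Fatou component of an entire function can be. Earlier constructions give $C^1$ curves. We obtain $C^\infty$ curves, and in fact curves in any Denjoy--Carleman class other than the analytic one, for all Fatou components of a function whose Julia set has dimension one. This is sharp: the boundary never contains a free analytic arc, and its outer component is never an analytic curve. In particular, the boundary components cannot all be circles. These results answer two questions in a survey of Bergweiler and Rempe and one of Burkart and Lazebnik. We also characterise the finitely connected examples up to conformal equivalence, and show that their shapes are $C^\infty$-dense. The proofs rest on modelling the iterates by power maps between annuli.
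\end{abstract}

\section{Introduction}

Let $f:\C\to\C$ be a transcendental entire function. Its \emph{Fatou set} $F(f)$ is the largest open set on which the iterates $f^n$ form a normal family, and its \emph{Julia set} is $J(f)=\C\setminus F(f)$. Baker showed that a component $U$ of $F(f)$ can be multiply connected \cite{Bak76}, and that in this case the domains $U_n:=f^n(U)$ are bounded, tend to infinity and eventually surround the origin \cite{Bak84}. Thus $U$ is a \emph{wandering domain}. Kisaka and Shishikura \cite{KS08} realised every finite connectivity, and proved that $U_n$ is doubly connected for large $n$ whenever $U$ is finitely connected.

Other kinds of wandering domains can have very general shapes. A round disc is a wandering domain of an entire function \cite{BT21}, and every bounded domain that is the interior of its closure is a wandering domain of a meromorphic function \cite{MRW}. In those constructions the iterates are injective on the domain. On our domain $U$ their degrees tend to infinity, and Mart\'i-Pete, Rempe and Waterman \cite{MRW} observed that the lack of injectivity excludes certain fractal shapes. As for regular shapes, Bishop \cite{Bis18} constructed multiply connected wandering domains bounded by $C^1$ curves, and Burkart and Lazebnik \cite{BL} obtained $C^1$ boundary curves by another method. To our knowledge, no example with $C^2$ boundary was known, and analytic boundary had not been excluded. Bergweiler and Rempe \cite[Section 6]{BR} pose three questions about a multiply connected Fatou component $U$ of an entire function.
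\begin{enumerate}[(Q1)]
\item How smooth can $\partial U$ be?
\item Can $\partial U$ consist of circles?
\item Which bounded multiply connected domains occur as $U$?
\end{enumerate}
We settle the first two, and we settle the third for finitely connected domains up to conformal equivalence.

Our approach comes from the internal dynamics of $U$. Bergweiler, Rippon and Stallard \cite[Theorem 1.1]{BRS13} proved that, for any $z_*\in U$,
\begin{equation}\label{eq:h}
h_U(z):=\lim_{n\to\infty}\frac{\log|f^n(z)|}{\log|f^n(z_*)|}
\end{equation}
is a non-constant positive harmonic function on $U$. While studying hyperbolic distances between orbits, Ferreira \cite{Fer} arrived at the following picture.

\begin{thmout}\label{thmA}
Let $U$ be a multiply connected Fatou component of a transcendental entire function $f$.
\begin{enumerate}[(i)]
\item If $U$ is doubly connected, there are conformal maps of the $U_n$ onto round annuli that turn each $f:U_n\to U_{n+1}$ into a power map.
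\item In general, the level curves of $h_U$ form a contracting lamination: the hyperbolic distance in $U_n$ between the $n$-th iterates of two points on one leaf tends to zero.
\end{enumerate}
\end{thmout}

In case (i) the leaves correspond to concentric circles, and they contract because they are wrapped more and more often around their images. We carry this picture to the boundary. For our examples, we start from the power maps and arrange for some of the circles to survive in the Julia set. For our obstruction, we show that the wrapping along the leaves would propagate across an analytic boundary. To state how closely the two results meet, we use the standard scale between analytic and $C^\infty$.

\begin{definition}
A \emph{weight} is a non-decreasing, logarithmically convex sequence $M=(M_m)_{m\ge0}$ with $M_0=1$ and $M_m^{1/m}\to\infty$. A Jordan curve is \emph{of class $\CM$} if near each point it has a parametrisation $\gamma$ with $\gamma'\neq0$ and $|\gamma^{(m)}|\le C^{m+1}m!\,M_m$ for all $m\geq0$ and some constant $C$.
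\end{definition}

These Denjoy--Carleman classes contain the analytic functions and are closed under composition \cite{Thi08}, so locally conformal maps preserve the regularity of a curve. Every curve of class $\CM$ is $C^\infty$, and the weight $M_m=\prod_{l=1}^m\log(l+e)$ even gives a quasianalytic class. If we allowed $M_m^{1/m}$ to stay bounded, we would get exactly the analytic curves. The following is proved in Sections \ref{sec:model} and \ref{sec:global}.

\begin{theorem}\label{thm:smooth}
For every weight $M$ there is a transcendental entire function $f$ with $F(f)\ne\emptyset$ such that
\begin{enumerate}[(i)]
\item every Fatou component is a multiply connected wandering domain, bounded by finitely many disjoint Jordan curves of class $\CM$, and has a doubly connected iterate;
\item every component of $J(f)$ is a point or a Jordan curve of class $\CM$;
\item $J(f)$ has Hausdorff dimension one.
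\end{enumerate}
Given any function $\rho(r)\to+\infty$, we can also arrange that $|f(z)|\le |z|^{\rho(|z|)}$ for large $|z|$.
\end{theorem}

Burkart and Lazebnik \cite[Section 1]{BL} asked whether a transcendental entire function can have both a doubly connected wandering domain and a Julia set of dimension one. Theorem \ref{thm:smooth} shows that it can.

Our second result, proved in Section \ref{sec:analytic}, completes the answer to (Q1) and gives a negative answer to (Q2). Write $\wt U$ for the union of $U$ and its bounded complementary components, and call $\partial\wt U$ the \emph{outer boundary} of $U$. A \emph{free analytic arc} of $\partial U$ is an arc $\psi((-1,1))\subset\partial U$, where $\psi$ is univalent in the unit disc and maps the upper half-disc into $U$.

\begin{theorem}\label{thm:analytic}
Let $U$ be a multiply connected Fatou component, of finite or infinite connectivity, of a transcendental entire function. Then
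\begin{enumerate}[(i)]
\item $\partial U$ contains no free analytic arc;
\item the outer boundary of $U$ is not an analytic Jordan curve.
\end{enumerate}
In particular, the components of $\partial U$ cannot all be circles.
\end{theorem}

Part (ii) needs its own argument, since holes of $U$ may accumulate everywhere on the outer boundary, as they do in Bishop's example.

We turn to (Q3). As $J(f)$ has no isolated points, a Fatou component of finite connectivity $k\geq2$ is conformally equivalent to a domain bounded by $k$ smooth curves. Which of these occur is an arithmetic matter.

\begin{definition}
Let $\Omega$ be a bounded domain whose boundary consists of $k\ge2$ disjoint $C^\infty$ Jordan curves. Let $\gamma$ be one of them, and let $\omega$ be the harmonic function in $\Omega$ with boundary values $1$ on $\gamma$ and $0$ elsewhere. We call $\gamma$ \emph{rational} if the periods of the conjugate function $\omega^*$ around the other $k-1$ curves are rational multiples of one another.
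\end{definition}

\begin{theorem}\label{thm:shape}
Let $\Omega$ be as in the definition, and let $M$ be a weight.
\begin{enumerate}[(i)]
\item $\Omega$ is conformally equivalent to a Fatou component of a transcendental entire function if and only if one of its boundary curves is rational.
\item There are embeddings $\varphi:\overline\Omega\to\C$, arbitrarily close to the identity in $C^\infty(\overline\Omega)$, such that $\varphi(\Omega)$ is a Fatou component of a transcendental entire function and is bounded by curves of class $\CM$.
\item If $\partial\Omega$ is analytic and the outer boundary is rational, then the maps in (ii) can be chosen conformal in $\Omega$.
\end{enumerate}
\end{theorem}

Thus annuli of every finite modulus occur, whereas for $k\ge3$ a generic conformal type does not. The proof is in Section \ref{sec:shape}. We do not characterise the Fatou components as subsets of the plane, nor the conformal types of the infinitely connected ones.

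\section{Power maps and smooth curves in the Julia set}\label{sec:model}

Here we build the functions used in Theorems \ref{thm:smooth} and \ref{thm:shape}. Like Baker's original example, they are infinite products that are close to monomials on large annuli. The point is where the zeros go. Their preimages must approach a chosen family of circles, to put these in the Julia set, but must do so very slowly compared with the growth of the degrees. Each zero then causes a tiny perturbation that is holomorphic on a comparatively wide strip. Obtaining smoothness from analytic perturbations on shrinking strips is familiar from the construction of Siegel discs with smooth boundaries \cite{ABC04}.

\subsection{The model}

Fix a weight $M$, an integer $d\ge2$, numbers $H\ge50d$ and $s\ge0$, and a Cantor set $K\subset\R$ with $\min K=s+H$ and $\max K=s+2H$. The bounded components of $\R\setminus K$ are its \emph{gaps}. We allow at most one gap to be declared \emph{empty}, and list the others as
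\[ (b_j-\delta_j,b_j+\delta_j),\qquad j\ge1,\qquad \delta_1\ge\delta_2\ge\cdots. \]
Put $\delta_0=H$ and $\mu(r)=\sup_{m\geq0} r^{-m}/M_m$, which is finite for all $r>0$. Choose integers $0=n_0<n_1<\cdots$ so large that
\begin{equation}\label{eq:nj}
\delta_j\ge H(3/4)^{n_j}\qquad\text{and}\qquad \mu(\delta_j/2)\le2^{n_j};
\end{equation}
for $j=0$ this is automatic. Define, for $x\geq0$,
\begin{equation}\label{eq:T}
T(x)=3H+dx+\sum_{j\ge1}(x-\ell_j)^+,\qquad\text{where }\ell_j=T^{n_j}(b_j).
\end{equation}
This is a recursive definition. One computes $\ell_j$ from the first $j-1$ terms of the sum. Since $T(b_j)>\max K+H$, the $\ell_j$ increase by more than $H$ at each step, so the remaining terms do not affect the computation. Put $\ell_0=0$ and $\Lambda=\{\ell_j:j\ge0\}$.

The intervals $I_n=T^n([s,T(s)))$, $n\ge0$, partition $[s,\infty)$. The set $K$ lies in $I_0$, at distance at least $H$ from its endpoints, and $\ell_j\in I_{n_j}$ for $j\ge1$. Let $C_n$ be the interval $[s+H,s+2H]$ with the $j$-th gap removed for each $j\geq 1$ with $n_j\le n$. Then $\bigcap_nC_n$ is the union of $K$ and the empty gap, if there is one. We also set
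\[ r_n=\tfrac12\min\{\delta_j:n_j\le n\},\qquad t_n=H(3/2)^n,\qquad \eps_n=e^{-t_n/3}. \]
By \eqref{eq:nj}, and since $H\ge100$,
\begin{equation}\label{eq:sizes}
r_n\ge\tfrac H2(3/4)^n,\qquad \mu(r_n)\le2^n,\qquad \eps_0<10^{-14},\qquad\eps_{n+1}<10^{-7}\eps_n.
\end{equation}

\begin{lemma}\label{lem:far}
We have $\dist(T^n(C_n),\Lambda)\ge t_n$. If $\dist(x,C_n)\le r_n$, then $\dist(T^n(x),\Lambda)\ge t_n/2$.
\end{lemma}
\begin{proof}
The interior of $I_n$ meets $\Lambda$ only if $n=n_j$ for some $j\ge1$, and then only at $T^n(b_j)$. The distance from $C_n$ to this $b_j$, and to the endpoints of $I_0$, is at least $2r_n$. Finally, $T^n$ expands distances by at least $2^n$, and $2^nr_n\ge t_n/2$.
\end{proof}

Our model map is
\[ G(x+iy)=T(x)+iT'(x)y,\qquad x\in(0,\infty)\setminus\Lambda. \]
On each vertical strip between consecutive points of $\Lambda$, it is complex affine with integer slope at least two. So it is the logarithmic lift of a power map between round annuli, as in Theorem~\ref{thmA}(i).

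\subsection{From the model to an entire function}

Let $Q$ be a monic polynomial of degree $d$ with all zeros in the closed unit disc, and put
\begin{equation}\label{eq:f}
f(z)=e^{3H}Q(z)\,\Pi(z),\qquad \Pi(z)=\prod_{j\ge1}\left(1+ze^{-\ell_j}\right).
\end{equation}
This is a transcendental entire function. Suppose that $x=\Re\zeta>0$ and $\tau=\dist(x,\Lambda)\ge2$. Then $f(e^\zeta)=\exp\hat f(\zeta)$, where $\hat f=G+u$ and
\[ u(\zeta)=\sum_{Q(a)=0}\Log(1-ae^{-\zeta})+\sum_{0<\ell_j<x}\Log(1+e^{\ell_j-\zeta})+\sum_{\ell_j>x}\Log(1+e^{\zeta-\ell_j}). \]
The function $u$ is $2\pi i$-periodic. As the $\ell_j$ are $H$-separated, summing geometric series gives
\begin{equation}\label{eq:u}
|u|,|u'|\le3de^{-\tau};\qquad\text{in particular, } |u|,|u'|\le\eps_n\text{ if }\tau\ge t_n/2-2.
\end{equation}

\begin{theorem}\label{thm:curves}
For each $k\ge0$ there is a $C^\infty$ diffeomorphism $\Theta_k$ of $\C^*$, with a lift $\Phi^{(k)}$ under $\exp$ satisfying $|\Phi^{(k)}-\id|\le2\eps_k$, such that the curves
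\[ \Gamma_x:=\Theta_k(\{|w|=e^x\}),\qquad x\in T^k(K), \]
have the following properties.
\begin{enumerate}[(i)]
\item $\Gamma_x$ is of class $\CM$, and $f(\Gamma_x)=\Gamma_{T(x)}$.
\item $\Gamma_x\subset J(f)$.
\item If $(x_-,x_+)$ is the empty gap, then $\Theta_0$ maps $\{e^{x_-}<|w|<e^{x_+}\}$ conformally onto a Fatou component of $f$.
\end{enumerate}
Moreover, $\Phi^{(0)}$ depends continuously on $Q$, and $\Phi^{(0)}-\id$ and each of its derivatives tend to zero as $H\to\infty$, uniformly in $\zeta$ and in all the other data.
\end{theorem}
\begin{proof}
Fix $k$. For $n\ge k$, consider the decreasing open sets
\[ \Sigma_n=\{\zeta:\dist(\Re\zeta,T^k(C_n))<r_n\}. \]
If $\zeta\in\Sigma_n$, then $\Re\zeta=T^k(x)$ with $\dist(x,C_n)<r_n$. By Lemma \ref{lem:far}, the points $\zeta_l=G^{l-k}(\zeta)$, $k\le l\le n+1$, are defined and depend holomorphically on $\zeta$, and $|u|,|u'|\le\eps_l$ on $\overline{D}(\zeta_l,1)$ for $l\le n$. So $\hat f$ expands distances in this disc by at least $3/2$. By Rouch\'e's theorem it has an inverse branch
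\[ \psi_l:D(\zeta_{l+1},1)\to D(\zeta_l,1), \]
which is $\frac23$-Lipschitz and satisfies $|\psi_l(\zeta_{l+1})-\zeta_l|\le\eps_l$. Put $\Phi_k=\id$ and
\[ \Phi_{n+1}(\zeta)=\psi_k\circ\cdots\circ\psi_n(\zeta_{n+1}). \]
Then $v_n:=\Phi_{n+1}-\Phi_n$ is holomorphic and $2\pi i$-periodic on $\Sigma_n$, and $|v_n|\le\eps_n$.

By mollifying an indicator function, choose $\chi_n:\R\to[0,1]$ equal to $1$ on $T^k(C_n)$ and to $0$ at distance at least $r_n/2$ from this set, with $|\chi_n^{(m)}|\le c_mr_n^{-m}$. Here the $c_m$ are absolute constants, and $c_1=8$. Define
\[ \Phi(\zeta)=\Phi^{(k)}(\zeta)=\zeta+\sum_{n\ge k}\chi_n(\Re\zeta)\,v_n(\zeta). \]
By Cauchy's estimates, the derivatives of order $m$ of the $n$-th term are at most $c_m'\eps_nr_n^{-m}$. Since $r_n\geq(3/4)^n$ and $\eps_n=\exp(-\frac H3(3/2)^n)$, these bounds are summable for every $m$, and their sums tend to zero as $H\to\infty$. Also $\|D(\Phi-\id)\|\le10\sum\eps_n/r_n<1/2$. Hence $\Phi$ is a $C^\infty$ diffeomorphism of $\C$ commuting with translation by $2\pi i$, and we define $\Theta_k(e^\zeta)=e^{\Phi(\zeta)}$. Each $v_n$ depends continuously on $Q$, so the last sentence of the theorem holds too.

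If $\Re\zeta\in T^k(\bigcap C_n)$, then $\Phi(\zeta)=\lim\Phi_n(\zeta)$, and therefore
\begin{equation}\label{eq:conj}
\hat f(\Phi^{(k)}(\zeta))=\Phi^{(k+1)}(G(\zeta)).
\end{equation}
In particular, $f^n(e^{\Phi(\zeta)})\to\infty$ uniformly in such $\zeta$. As the $\psi_l$ are contractions,
\begin{equation}\label{eq:unique}
\text{$\Phi(\zeta)$ is the only point $\xi$ with $|\hat f^{\,l-k}(\xi)-\zeta_l|<1$ for all $l\ge k$.}
\end{equation}

On a line $\Re\zeta=x\in T^k(K)$, Cauchy's estimates and \eqref{eq:sizes} give
\[ \sum_n|v_n^{(m)}|\le m!\sum_n\eps_nr_n^{-m}\le m!\,M_m\sum_n2^n\eps_n\le m!\,M_m. \]
Together with \eqref{eq:conj}, this proves (i).

For (ii), let $\zeta=T^k(x)+iy$ with $x\in K$. Since $K$ is a Cantor set, $b_j\to x$ along some sequence $j\to\infty$. For $n=n_j>k$, the map $G^{n-k}$ takes the line with real part $T^k(b_j)$ onto the line with real part $\ell_j$, stretching it by at least $2^{n-k}$. So there are points $\zeta^j\to\zeta$ with
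\[ \Re\zeta^j=T^k(b_j)\qquad\text{and}\qquad \exp G^{n-k}(\zeta^j)=-e^{\ell_j}. \]
As $b_j\in C_{n-1}$, the point $\Phi_n(\zeta^j)$ is defined and lies within $2\eps_n$ of $\Phi(\zeta^j)$. Thus the points $\exp\Phi_n(\zeta^j)$ converge to $e^{\Phi(\zeta)}$, and they are mapped to $0$ by $f^{n-k+1}$. The orbit of $e^{\Phi(\zeta)}$ tends to infinity, so the iterates are not equicontinuous at this point.

Finally, $\Phi=\lim\Phi_n$ is holomorphic over the empty gap when $k=0$. The iterates tend uniformly to infinity on the image annulus, and its boundary lies in $J(f)$ by (ii). This proves (iii).
\end{proof}

\section{A function whose Fatou components are all smooth}\label{sec:global}

We now prove Theorem \ref{thm:smooth}. In Section \ref{sec:model}, take
\[ Q(z)=z(z+1),\qquad H=100,\qquad s=0, \]
a Cantor set $K$ of Hausdorff dimension zero, and no empty gap. As in \cite{Bis18}, we sort the points of $J(f)$ according to whether their orbits come close to the zeros of $f$ infinitely often. We first construct a set $N$ that contains all these orbits.

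Extend $T$ by $T(x)=3H+x$ for $x<0$. By \eqref{eq:u}, and directly from \eqref{eq:f} when $|z|\le e^{-2}$,
\begin{equation}\label{eq:rough}
\bigl|\log|f(z)|-T(\log|z|)\bigr|<1\qquad\text{if }\dist(\log|z|,\Lambda)\ge2.
\end{equation}
The zeros of $f$ are $z_{-1}=0$ and $z_j=-e^{\ell_j}$, $j\ge0$. They lie in $J(f)$, because $0$ is a repelling fixed point. Set $\ell_{-1}=n_{-1}=0$ and
\[ A_{-1}=D(0,e^{-2}),\qquad A_j=\{z:|\log|z|-\ell_j|<2\}\quad(j\ge0). \]
For $j\ge-1$, the only zero in $A_j$ is the simple zero $z_j$, and $|f|>R_j:=\exp(T(\ell_j-2)-1)$ on $\partial A_j$. So each $w\in D(0,R_j)$ has exactly one preimage $\phi_j(w)$ in $A_j$. Put
\[ \rho_j=\exp T(\ell_j-t_{n_j}/2),\qquad\Delta_j=\phi_j(\overline D(0,\rho_j)),\qquad \Delta_j'=\phi_j(\overline D(0,2\rho_j)). \]

We write $\br z=\max(1,|z|)$, and $\|g'(z)\|=|g'(z)|\br z/\br{g(z)}$ for a holomorphic map $g$. The Schwarz lemma, applied to $\log\phi_j$ (or to $\phi_{-1}$), gives $|\phi_j'|/\br{\phi_j}\le6/R_j$ on $D(0,R_j/2)$. Since $12\rho_j/R_j\le12\exp(3-t_{n_j}/2)\le\eps_{n_j}$, we obtain
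\begin{equation}\label{eq:Delta}
\|f'\|\ge1/\eps_{n_j}\ \text{ on }\Delta_j,\qquad \Delta_j'\subset D(z_j,2\eps_{n_j}\br{z_j}).
\end{equation}
Finally, define
\[ E_n=T^n\bigl(K\cup\{b_j:n_j>n\}\bigr),\quad N_n=\{z:\dist(\log|z|,E_n)\le1\},\quad N=\bigcup_{n\ge0}N_n\cup\bigcup_{j\ge-1}\Delta_j. \]
We have $E_n\subset T^n(C_n)$. By Lemma \ref{lem:far}, the sets $N_n$ and $\Delta_j$ form a locally finite family of disjoint compact sets, and $N\cap A_j=\Delta_j$.

\begin{claim}\label{cl:N}
$f^{-1}(N)\subset N$.
\end{claim}
\begin{proof}
Let $Y=\Lambda\cup\bigcup E_n$. Since $T(E_n)=E_{n+1}\cup\{\ell_j:n_j=n+1\}$, we have
\[ Y\cap(2H,\infty)=T\Bigl(\bigcup E_n\Bigr)\subset[5H,\infty). \]
Suppose that $f(z)\in N$, and put $x=\log|z|$ and $y=\log|f(z)|$. If $y>1$, then $\dist(y,Y)\le1$.

Assume first that $z$ lies in no $\overline{A_j}$. Then $x>2$ and $|y-T(x)|<1$, so $y>3H$. Hence $|T(x)-T(x')|\le2$ for some $n$ and some $x'\in E_n$. This gives $|x-x'|\le1$, so $z\in N_n$.

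Now assume that $z\in\overline{A_j}$. By \eqref{eq:rough} and the maximum principle, $y<T(\ell_j+2)+1$. The interval $[\log\rho_j-1,\,T(\ell_j+2)+2]$ misses $Y$: it lies in $(2H,5H)$ if $j\le0$, and in the image of the $j$-th gap under $T^{n_j+1}$ if $j\ge1$. Therefore $|f(z)|\le\rho_j$, and $z\in\Delta_j$.
\end{proof}

Let $X$ be the set of points whose whole orbit lies in $N$. By Claim \ref{cl:N} and Montel's theorem, $X$ is completely invariant, $\C\setminus N\subset F(f)$, and $J(f)\subset X$. Write $B(z)=D(z,\br z/2)$.

\begin{claim}\label{cl:expand}
Let $m\ge1$.
\begin{enumerate}[(i)]
\item If $z\in X$, then $\|(f^m)'(z)\|\ge(3/2)^m$, and there is a branch $B(f^m(z))\to B(z)$ of $f^{-m}$ taking $f^m(z)$ to $z$.
\item If $w\in X$, then $\sum_{f^m(z)=w}\|(f^m)'(z)\|^{-1}\le2$.
\end{enumerate}
\end{claim}
\begin{proof}
It suffices to prove (i) for $m=1$. For $z\in\Delta_j$ it follows from \eqref{eq:Delta}. For $z=e^\zeta\in N_n$, we have $\|f'(z)\|=|\hat f'(\zeta)|$, and $\hat f$ expands distances in $D(\zeta,1)$ by at least $2-\eps_n$. Its inverse thus takes $D(\hat f(\zeta),\log2)$ into $D(\zeta,0.35)$. Exponentiating gives the required branch.

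For (ii), give $z\in N$ the \emph{generation} $\nu(z)=n$ if $\log|z|\in I_n$, and $\nu(z)=0$ if $|z|<1$. Points of $N_n\cap X$ have generation $n$, and their images have generation $n+1$. Images of points of $\Delta_j\cap X$ have generation at most $n_j+1$. Put $\lambda(z)=2-2^{-\nu(z)}\in[1,2)$. By induction on $m$, it is enough to show that
\begin{equation}\label{eq:transfer}
\sum_{f(z)=w}\lambda(z)\|f'(z)\|^{-1}\le\lambda(w).
\end{equation}
Let $n=\nu(w)$. If $n=0$, all preimages of $w$ lie in the sets $\Delta_j$, at most one in each. The sum is then at most $2\sum_j\eps_{n_j}\le6\eps_0<1$.

If $n\ge1$, only the $\Delta_j$ with $n_j\ge n-1$ can contain preimages, and they contribute at most $6\eps_{n-1}$. The other preimages lie in $N_{n-1}$ and satisfy $|T(\log|z|)-\log|w||\le\eps_{n-1}$. So they lie in one thin round annulus, over which $T'$ is a constant integer $e$. On the corresponding strip, $\hat f$ is injective, $\hat f(\zeta+2\pi i)=\hat f(\zeta)+2\pi ie$, and $|\hat f'|\ge e-\eps_{n-1}$. Hence there are at most $e$ such preimages, and the sum in \eqref{eq:transfer} is at most
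\[ (2-2^{1-n})(1+\eps_{n-1})+6\eps_{n-1}\le2-2^{-n}.\qedhere \]
\end{proof}

\begin{claim}\label{cl:Z}
Let $Z$ be the set of points of $X$ whose orbits visit $\bigcup\Delta_j$ infinitely often. Then each point of $Z$ is a component of $J(f)$, and $\dim_HZ\le1$.
\end{claim}
\begin{proof}
Let $z\in Z$ and $w=f^m(z)\in\Delta_j$, and let $\psi$ be the branch from Claim \ref{cl:expand}(i). By \eqref{eq:Delta}, $\Delta_j'\subset D(w,\br w/4)$. Also $\partial\Delta'_j\subset A_j\setminus\Delta_j\subset F(f)$. So $\psi(\Delta_j')$ is a closed Jordan domain with boundary in $F(f)$. It contains $z$ and the point $z'=\psi(z_j)\in J(f)$. By Koebe's distortion theorem, its diameter is at most
\[ C\br z\,\eps_{n_j}\|(f^m)'(z')\|^{-1}, \]
with $C$ absolute. This tends to zero as $m\to\infty$, which proves the first assertion.

For $R\geq1$ and any $m_0$, it follows that $Z\cap D(0,R)$ is covered by the discs with centres $z'\in f^{-m}(z_j)$ and radii $CR\eps_{n_j}\|(f^m)'(z')\|^{-1}$, where $j\ge-1$ and $m\ge m_0$. For $p>1$, Claim \ref{cl:expand} bounds the sum of the $p$-th powers of these radii by
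\[ 2(CR)^p\sum_j\eps_{n_j}\sum_{m\ge m_0}(2/3)^{m(p-1)}, \]
which tends to zero as $m_0\to\infty$.
\end{proof}

\begin{claim}\label{cl:curves}
If $f^{l-k}(z)\in N_l$ for all $l\ge k$, then $z\in\Gamma_x$ for some $x\in T^k(K)$.
\end{claim}
\begin{proof}
Write $z=e^\xi$ and $\xi_l=\hat f^{\,l-k}(\xi)$. The map $G$ is affine on $D(\xi_l,1)$ with slope at least two, and $|G(\xi_l)-\xi_{l+1}|\le\eps_l$. So the image of $\overline D(\xi_l,\frac12)$ contains $\overline D(\xi_{l+1},\frac12)$. By compactness there is $\zeta$ with $|G^{l-k}(\zeta)-\xi_l|\le\frac12$ for all $l\geq k$. Write $\Re\zeta=T^k(x')$. Then $\dist(T^l(x'),E_l)\le2$, so $x'$ lies within $2^{1-l}$ of $K\cup\{b_j:n_j>l\}$. Letting $l\to\infty$ gives $x'\in K$, and $\xi=\Phi^{(k)}(\zeta)$ by \eqref{eq:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $K_*=\bigcup_kT^k(K)$ and $\Gamma=\bigcup_{x\in K_*}\Gamma_x$. The last two claims and Theorem \ref{thm:curves}(ii) give
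\[ J(f)=X=Z\cup\bigcup_{m\ge0}f^{-m}(\Gamma). \]
By Claim \ref{cl:expand}, this set contains no critical points. The set $\Gamma$ is a countable union of diffeomorphic images of products $T^k(K)\times S^1$, each of Hausdorff dimension one. This proves (iii).

Let $J_0$ be a component of $J(f)$ with more than one point. It misses $Z$, and each of its iterates lies in a single $N_n$ or $\Delta_j$. By Claim \ref{cl:curves} and connectedness, some $f^m(J_0)$ lies in a single $\Gamma_x$. Thus $J_0$ is a component of the one-dimensional manifold $f^{-m}(\Gamma_x)$. It is compact, since it lies in a component of $N$. So it is a Jordan curve of class $\CM$, which proves (ii).

The components of $\C\setminus\Gamma$ are the inside $W_0$ of $\Gamma_H$ and the annuli $W_I$ between $\Gamma_x$ and $\Gamma_{x'}$, where $I=(x,x')$ is a bounded component of $\R\setminus K_*$. Each such $I$ is an iterate of a gap of $K$ or of $(2H,5H)$. Define successors by $W_0'=W_{(2H,5H)}$ and $W_I'=W_{T(I)}$.

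For each component $W$ we have $f(\partial W)\subset\partial W'$. So the number of solutions of $f(z)=w$ in $W$ is constant for $w$ in each component of $\C\setminus\partial W'$. On the unbounded component it is zero. On the hole of $W'$, which contains $0$, it is the number of zeros $z_j$ in $W$. If $z_j\in W$, then $\Delta_j\subset W$ and the hole of $W'$ lies in $D(0,\rho_j)$. Hence all preimages in $W$ of points of the hole lie in $\bigcup\Delta_j$. We conclude that
\begin{equation}\label{eq:succ}
f(W\setminus N)\subset W',\qquad\text{and}\qquad f(W)\subset W'\ \text{ if $W$ contains no zero of $f$.}
\end{equation}

Call $I$ \emph{free} if none of the intervals $T^n(I)$, $n\geq0$, meets $\Lambda$. For free $I$, the iterates tend uniformly to infinity on $W_I$, by \eqref{eq:succ}. As $\partial W_I\subset J(f)$, the annulus $W_I$ is then a wandering domain. The orbit of each gap meets $\Lambda$ once, and that of $(2H,5H)$ never does, so every $I$ has a free iterate. Every orbit in $F(f)$ eventually leaves $N$ for good, and hence enters some $W_I$ with $I$ free.

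So each Fatou component $V$ is a component of some $f^{-m}(W_I)$ with $I$ free. It is bounded, because it misses $\Gamma$. Hence it maps properly onto $W_I$ and is multiply connected. Near any point of the closed one-dimensional manifold $f^{-m}(\partial W_I)$, the set $f^{-m}(W_I)$ occupies exactly one side. Therefore $\partial V$ is a compact, relatively open subset of this manifold, and so is a finite union of Jordan curves of class $\CM$. This proves (i).

It remains to control the growth. By \eqref{eq:f}, $\log|f(z)|\le T(x)+O(1)$ for $x=\log|z|\ge0$. On $[\ell_j,\ell_{j+1}]$ we have $T(x)\le3H+(j+2)x$, and $\ell_j\ge2^{n_j}$ for $j\geq1$. So it suffices to choose each $n_j$ so large that, in addition to \eqref{eq:nj}, $\rho(e^x)\ge j+3$ for all $x\ge2^{n_j}$.
\end{proof}

\section{The contracting lamination and analytic boundaries}\label{sec:analytic}

This section contains the proof of Theorem \ref{thm:analytic}. Throughout it, $f$ is an arbitrary transcendental entire function with a multiply connected Fatou component $U$. By Harnack's inequality, the convergence in \eqref{eq:h} is locally uniform. We need two more known facts. The first is \cite[Theorem 1.6(a),(b)]{BRS13}, and the second is due to Dom\'inguez \cite{Dom97}.

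\begin{lemma}\label{lem:known}
\begin{enumerate}[(i)]
\item The function $h_U$ extends continuously to $\partial U\setminus\partial\wt U$, where it equals $\inf_Uh_U$.
\item The singleton components of $J(f)$ are dense in $J(f)$.
\end{enumerate}
\end{lemma}

If $v$ is harmonic near a smooth Jordan curve $c$, let $\flux(v,c)$ be the integral over $c$ of its outward normal derivative. Recall also that every compact subset of $\wt U$ is surrounded by a smooth Jordan curve in $U$.

\begin{lemma}\label{lem:fill}
\begin{enumerate}[(i)]
\item The domain $\wt U$ is a component of $f^{-n}(\wt U_n)$, so $f^n:\wt U\to\wt U_n$ is proper.
\item Every smooth Jordan curve $c\subset U$ satisfies $\flux(h_U,c)\ge0$, with strict inequality if $c$ surrounds a point of $J(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be the component of $f^{-n}(\wt U_n)$ containing $U$. By the maximum principle, $W$ is simply connected, so it contains $\wt U$. It is bounded, since it misses $U_m$ for large $m$. Thus $f^n:W\to\wt U_n$ is proper. Given $z\in W$, choose a Jordan curve in $U_n$ that surrounds $f^n(z)$ and all critical values of $f^n|_W$. By the Riemann--Hurwitz formula, its preimage in $W$ is a single Jordan curve, which surrounds $z$. This curve lies in $F(f)$ and meets $U$, so it lies in $U$. Hence $z\in\wt U$.

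For (ii), extend $h_U$ to $\wt U$ by the value $\inf_U h_U$. By Lemma \ref{lem:known}(i), the extension is continuous and subharmonic. The flux is the mass of its Laplacian inside $c$. If $c$ surrounds a point of $J(f)$, then the extension is non-constant inside $c$ and attains its minimum there, so it is not harmonic there.
\end{proof}

Now let $W$ be either $U$ or $\wt U$. Suppose that $\gamma\subset\partial W$ is an open analytic arc or an analytic Jordan curve, and that the Schwarz reflection $S$ in $\gamma$ is an anticonformal involution of an open set
\[ O=O^+\sqcup\gamma\sqcup S(O^+),\qquad\text{where $O^+\subset W$ is a domain.} \]
We will show that $S$ carries the lamination of $U$ to the other side of $\gamma$.

Put $h=h_U$, and take $a\in U\cap O^+$ with $\nabla h(a)\ne0$. Near $a$ there is a conformal coordinate $\kappa$ with $\Re\kappa=h$, in which the leaves are vertical. Let $L_n=\log|f^n(z_*)|$, so that $L_n\to\infty$. By \eqref{eq:h}, there are real constants $y_n$ such that
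\[ \kappa_n:=\frac{\log f^n}{L_n}+iy_n\to\kappa \]
near $a$. Fix a small open square $R$, centred at $\kappa(a)$ and with sides parallel to the axes, on which $\kappa^{-1}$ and $\kappa_n^{-1}$ (for large $n$) are defined and take values in $U\cap O^+$. Then $f^n\circ\kappa_n^{-1}$ has period $2\pi i/L_n$. This is the local form of the wrapping along the leaves. The next lemma says that a similar periodicity holds after reflection.

\begin{lemma}\label{lem:period}
There are positive numbers $\tau_n\to0$ such that, for large $n$, the function $Y_n=f^n\circ S\circ\kappa_n^{-1}$ satisfies $Y_n(\xi+i\tau_n)=Y_n(\xi)$ whenever $\xi,\xi+i\tau_n\in R$.
\end{lemma}
\begin{proof}
Choose an integer $m$ and a neighbourhood of $a$ on which the harmonic measure of $\gamma$ in $O^+$ exceeds $1/m$. Let $n$ be large, and put $W_n=f^n(W)$. Then $W$ is a bounded component of $f^{-n}(W_n)$, so $f^n:W\to W_n$ is proper and has finitely many critical values. In the chosen neighbourhood we can find points $a_0,\dots,a_m$ with
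\[ \kappa_n(a_k)=\kappa_n(a_0)+2\pi ik/L_n, \]
whose common image $w=f^n(a_k)$ is not one of these critical values.

Let $\beta$ be a Brownian path started at $w$ and stopped on leaving $W_n$. Almost surely it avoids the critical values, so it has a unique lift $\beta_k$ starting at $a_k$. By conformal invariance of Brownian motion \cite[Chapter 7]{MP10}, properness, and uniqueness of lifts, each $\beta_k$ is a time-changed Brownian path from $a_k$, stopped on leaving $W$. Hence, with probability greater than $1/m$, the path $\beta_k$ stays in $O^+$ until it ends at a point of $\gamma$ that is not critical for $f^n$. These $m+1$ events cannot be pairwise disjoint. We therefore fix a path $\beta$ and indices $k<l$ for which both $\beta_k$ and $\beta_l$ behave in this way. Call their endpoints $p$ and $p'$.

For each time $t$, including the final one, let $\sigma_t$ be the conformal germ with
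\[ \sigma_t(\beta_k(t))=\beta_l(t)\qquad\text{and}\qquad f^n\circ\sigma_t=f^n. \]
These germs form an analytic continuation along $\beta_k$. In the coordinate $\kappa_n$, the initial germ is translation by $i\tau_n$, where $\tau_n=2\pi(l-k)/L_n\le2\pi m/L_n$.

We claim that the final germ $\sigma$ maps $\gamma$ into $\gamma$. Take a small neighbourhood $B$ of $p$ such that $B\cap O^+$ is connected and $\sigma(B)\subset O$. The connected set $\sigma(B\cap O^+)$ lies in $f^{-n}(W_n)$ and contains a tail of $\beta_l$, so it lies in $W$. It thus misses $\gamma$, and so lies in $O^+$. Consequently $\sigma(B\cap\gamma)\subset O^+\cup\gamma$. But $f^n$ maps $\sigma(B\cap\gamma)$ into $\partial W_n$, so this set misses $O^+$. The claim follows.

By the identity theorem, $S\circ\sigma=\sigma\circ S$ near $p$. Hence
\[ f^n\circ S\circ\sigma=f^n\circ\sigma\circ S=f^n\circ S \]
there. Both lifts stay in $O$, where $S$ is defined, so this identity continues back along $\beta_k$ to the initial germ. It gives $Y_n(\xi+i\tau_n)=Y_n(\xi)$ near $\kappa_n(a_0)$, and hence on the whole rectangle $R\cap(R-i\tau_n)$.
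\end{proof}

\begin{lemma}\label{lem:reflect}
\begin{enumerate}[(i)]
\item $S(U\cap O^+)\subset F(f)$.
\item If $D\subset U\cap O^+$ is a domain and $S(D)$ lies in a multiply connected Fatou component $V$, then $h_V\circ S=\alpha h_U+\alpha'$ on $D$ for some real constants $\alpha,\alpha'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that (i) fails. The Julia set has no isolated points, and the critical points of $h$ are isolated. So, by Lemma \ref{lem:known}(ii), we can choose $a$ as above such that $\{S(a)\}$ is a component of $J(f)$. By complete invariance, $S(\kappa_n^{-1}(\xi))\in J(f)$ if and only if $Y_n(\xi)\in J(f)$. This holds for $\xi=\kappa_n(a)$, and therefore, by Lemma \ref{lem:period}, for all $\xi\in R\cap(\kappa_n(a)+i\tau_n\mathbb Z)$. Let $n\to\infty$. Since $J(f)$ is closed, it contains the image under $S\circ\kappa^{-1}$ of the vertical segment in $R$ through $\kappa(a)$. This is an arc through $S(a)$, a contradiction.

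For (ii), choose $a\in D$, and choose $R$ so small that $\kappa^{-1}(\overline R)\subset D$. By \eqref{eq:h} for $V$, the function $h_V\circ S\circ\kappa^{-1}$ is a locally uniform limit on $R$ of constant multiples of $\log|Y_n|$. By Lemma \ref{lem:period}, it depends only on $\Re\xi$. Being harmonic, it is affine in $\Re\xi$. This proves the identity near $a$, and hence on $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
If $\gamma$ is a free analytic arc of $\partial U$, take $W=U$ and let $O^+\subset U$ be the image of the half-disc. Lemma \ref{lem:reflect}(i) gives $J(f)\cap O=\gamma$. This contradicts Lemma \ref{lem:known}(ii), and so proves (i).

Suppose next that $\gamma=\partial\wt U$ is an analytic Jordan curve, and take $W=\wt U$. Choose a smooth Jordan curve $c_0\subset U$ that surrounds a point of $J(f)$, and is so close to $\gamma$ that we may take $O^+$ to be the annulus between $c_0$ and $\gamma$. Then $D=U\cap O^+$ is the part of $U$ outside $c_0$, so it is connected. Let $c_1\subset D$ be a smooth Jordan curve surrounding $c_0$.

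By Lemma \ref{lem:reflect}(i), $S(D)$ lies in a Fatou component $V$. This component is multiply connected, because $S(c_1)$ surrounds $\gamma\subset J(f)$. So $h_V\circ S=\alpha h_U+\alpha'$ on $D$. The reflection takes the outward normal of $c_1$ to the inward normal of $S(c_1)$. Hence
\[ \alpha\flux(h_U,c_1)=-\flux(h_V,S(c_1)), \]
and $\alpha<0$ by Lemma \ref{lem:fill}(ii).

On the other hand, $D\neq O^+$ by part (i), so $O^+$ contains a complementary component of $U$. Surround it by a smooth Jordan curve $c_2\subset D$ whose inside lies in $O^+$. The reflection maps the inside of $c_2$ onto the inside of $S(c_2)$. Hence
\[ \alpha\flux(h_U,c_2)=\flux(h_V,S(c_2)), \]
and now Lemma \ref{lem:fill}(ii) gives $\alpha\ge0$. This contradiction proves (ii).
\end{proof}

\section{The shapes of finitely connected wandering domains}\label{sec:shape}

It remains to prove Theorem \ref{thm:shape}. The main work is in part (iii). We first move $\Omega$ conformally to a domain that a polynomial maps onto a round annulus, and then place that annulus over the empty gap. Both steps must leave the conformal type exactly unchanged, which we ensure by interpolating at the critical points.

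Suppose that $g$ is holomorphic near $\overline\Omega$, has no critical points on $\partial\Omega$, and maps $\Omega$ properly onto a round annulus $A$. Let $c_1,\dots,c_l$ be its critical points in $\Omega$, with local degrees $m_1,\dots,m_l$, and put $q(z)=\prod_j(z-c_j)^{m_j}$. For $v$ holomorphic in $\Omega$, let $\mathcal I(v)$ be the polynomial of degree less than $\deg q$ such that $(v-\mathcal I(v))/q$ is holomorphic. The operator $\mathcal I$ is linear and continuous. If there are no critical points, then $q=1$ and $\mathcal I=0$.

\begin{lemma}\label{lem:lift}
Let $g_n$ be holomorphic functions converging uniformly to $g$ near $\overline\Omega$. Let $\theta_n\to\id$ in $C^\infty(\overline A)$, with $\theta_n$ holomorphic in $A$. Suppose that $\mathcal I(g_n-\theta_n\circ g)=0$. Then, for large $n$, there are embeddings $\varphi_n$ of $\overline\Omega$, conformal in $\Omega$, such that $g_n\circ\varphi_n=\theta_n\circ g$ and $\varphi_n\to\id$ in $C^\infty(\overline\Omega)$.
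\end{lemma}
\begin{proof}
Near $c_j$, write $g=g(c_j)+\kappa^{m_j}$ with $\kappa$ conformal. Put $w_n=\theta_n(g(c_j))$. Both $g_n-w_n$ and $\theta_n\circ g-w_n$ vanish to order at least $m_j$ at $c_j$, and both converge to $\kappa^{m_j}$. So, on a fixed disc about $c_j$, they equal $\kappa_n^{m_j}$ and $\tilde\kappa_n^{m_j}$ respectively, where $\kappa_n,\tilde\kappa_n\to\kappa$. On a smaller disc, set $\varphi_n=\kappa_n^{-1}\circ\tilde\kappa_n$.

Away from the critical points, let $\varphi_n(z)$ be the unique solution $z'$ close to $z$ of $g_n(z')=\theta_n(g(z))$. By uniqueness, the definitions agree on overlaps. The resulting maps converge to the identity in $C^\infty(\overline\Omega)$, so they are embeddings for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}(iii)]
Let $\omega$ be the harmonic measure of the outer boundary. By hypothesis, there is $t>0$ such that $g=\exp(t(\omega+i\omega^*))$ is single-valued. It maps $\Omega$ properly onto $\{1<|w|<e^t\}$. It extends holomorphically across $\partial\Omega$, and has no critical points on $\partial\Omega$. For small $\eta>0$, let $\Omega_\eta\supset\overline\Omega$ be the domain bounded by the level curves $|g|=1-\eta$ near the inner boundary curves and $|g|=e^t+\eta$ near the outer one.

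\emph{Step 1: replacing $g$ by a polynomial.} Fix a small $\eta$, and apply Cauchy's formula to the power $g(z)^n$ in $\Omega_{2\eta}$. On $\overline{\Omega_\eta}$, the integrals over the inner curves are $O((1-2\eta)^n)$. The integral over the outer curve is holomorphic on the whole inside of that curve. By Runge's theorem, there are therefore polynomials $P_n$ with
\[ P_n(z)-g(z)^n=O((1-2\eta)^n)\qquad\text{on }\overline{\Omega_\eta}. \]
Subtracting $\mathcal I$ of this difference from $P_n$ preserves the estimate, so we may assume that the difference is divisible by $q$. Since $|g|\ge1-\eta$ on $\Omega_\eta$, the quotient $P_n(z)/g(z)^n$ tends uniformly to $1$ there. So, with the principal root, the functions
\[ g_n(z)=g(z)\left(\frac{P_n(z)}{g(z)^n}\right)^{1/n} \]
tend to $g$ and satisfy $\mathcal I(g_n-g)=0$. Lemma \ref{lem:lift}, with $\theta_n=\id$, gives conformal maps $\varphi_n\to\id$ such that $P_n(\varphi_n(z))=g(z)^n$. In particular, $\deg P_n\ge n$, and the critical points of $P_n$ in $\varphi_n(\overline\Omega)$ correspond to those of $g$, with the same local degrees.

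It is thus enough to find the required conformal maps for $\varphi_n(\Omega)$, with $n$ large and fixed. The problem is unchanged by rescaling the plane. So we may now assume that $g=P$ is a monic polynomial of degree $d>\max(1,\deg q)$ with all zeros in the open unit disc, that it maps $\Omega$ properly onto $A=\{e^\alpha<|w|<e^\beta\}$, and that it has no critical points on $\partial\Omega$.

\emph{Step 2: attaching the model.} Let $\mathcal B$ be a closed ball about $0$ in the space of polynomials of degree less than $\deg q$, so small that $P+p$ has all zeros in the unit disc for every $p\in\mathcal B$. For large $H$, take $s=3H/2$ and a Cantor set $K$ with empty gap $(3H+\alpha,3H+\beta)$, and fix the $n_j$. For $p\in\mathcal B$, apply Theorem \ref{thm:curves} with $Q=P+p$. This gives a function $f_p=e^{3H}(P+p)\Pi$ and a diffeomorphism $\Theta_0$. Put
\[ \theta_p(w)=e^{-3H}\Theta_0(e^{3H}w). \]
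This map is holomorphic in $A$ and depends continuously on $p$. As $H\to\infty$, we have $\Pi\to1$ locally uniformly, and $\theta_p\to\id$ in $C^\infty(\overline A)$ uniformly in $p$. So, for large $H$, the continuous map
\[ p\mapsto\mathcal I\left(\frac{\theta_p\circ P}{\Pi}-P\right) \]
takes $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $p=p(H)$, and $p(H)\to0$ as $H\to\infty$. For this $p$, the function $(P+p)\Pi-\theta_p\circ P$ is divisible by $q$.

Apply Lemma \ref{lem:lift} along a sequence $H\to\infty$. We obtain embeddings $\varphi$ of $\overline\Omega$, conformal in $\Omega$ and tending to the identity, such that
\[ f_p(\varphi(z))=\Theta_0(e^{3H}P(z)),\qquad z\in\overline\Omega. \]
By Theorem \ref{thm:curves}, $f_p$ maps $\varphi(\Omega)$ into $F(f_p)$, and maps $\varphi(\partial\Omega)$ into $\Gamma_{3H+\alpha}\cup\Gamma_{3H+\beta}\subset J(f_p)$. Hence $\varphi(\Omega)$ is a Fatou component. For large $H$ there are no critical points of $f_p$ on its boundary, which is therefore of class $\CM$.
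\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}(i) and (ii)]
Suppose that a boundary curve of $\Omega$ is rational. Map $\Omega$ conformally onto a bounded domain with analytic boundary, so that this curve becomes the outer boundary. Periods are conformally invariant, so (iii) applies.

Conversely, let $\Omega$ be conformally equivalent to a Fatou component $U$ of a transcendental entire function $f$. By \cite[Theorem A]{KS08}, some $U_n$ is doubly connected. Composing $f^n$ with a uniformisation of $U_n$, we get a proper map $g:U\to\{1<|w|<e^t\}$. By Lemma \ref{lem:fill}(i), $f^n$ takes the outer boundary of $U$ to that of $U_n$, and all other boundary components to the inner one. So we may assume that $t^{-1}\log|g|$ is the harmonic measure of the outer boundary of $U$. Its conjugate $t^{-1}\arg g$ has all periods in $2\pi t^{-1}\mathbb Z$. The corresponding boundary curve of $\Omega$ is therefore rational. This proves (i).

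For (ii), we may assume after a $C^\infty$-small perturbation that $\partial\Omega$ is analytic. The harmonic measure $\omega$ of the outer boundary then extends harmonically across $\partial\Omega$, with non-zero gradient there. Choose a point $a_j$ in the interior of each hole, and consider
\[ \omega(z)+\sum_{j=1}^{k-1}\eta_j\log|z-a_j| \]
for small real $\eta_j$. Its level curves of heights $0$ and $1$ near $\partial\Omega$ are analytic, and converge to $\partial\Omega$ in $C^\infty$ as the $\eta_j$ tend to zero. In the domain that they bound, this function is the harmonic measure of the outer boundary. The period around the $j$-th hole has changed by $2\pi\eta_j$. So we can make all these periods rational with arbitrarily small $\eta_j$, and then apply (iii).
\end{proof}

\begin{remark}
For $k\ge3$, the last perturbation also shows that prescribing the ratio of two periods is a nowhere dense condition on $\Omega$ in the $C^\infty$ topology. It is a closed condition, and a M\"obius transformation lets any boundary curve play the role of the outer one. By Baire's theorem, a generic $\Omega$ has no rational boundary curve. Such a domain is a wandering domain of a meromorphic function \cite{MRW}, yet it is not conformally equivalent to any Fatou component of a transcendental entire function.
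\end{remark}

\end{document}
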